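\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\pK}{\phi_{\mathrm K}}
\newcommand{\Ni}{N_{\mathrm{irr}}}
\newcommand{\Nh}{N_{\mathrm{hex}}}
\newcommand{\doct}{\delta_{\mathrm{oct}}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

\title{FCC crystallization in a three-dimensional Coulomb mixture at strong charge contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two species of positive point charges, with charge ratio $Z$, in a uniform neutralizing background in three dimensions. Suppose that the heavy ions carry a fraction of the total charge slightly above $\pi/\sqrt{18}$. We prove that in every ground state they are arranged locally as a face-centered cubic crystal, up to a density of defects that is $O(Z^{-2/3})$ in the thermodynamic limit. No lattice structure is assumed, the interaction is purely Coulombic, and a similar bound holds at low positive temperature. As $Z\to\infty$ the light ions become a fluid governed by an obstacle problem, and for this limit the face-centered cubic lattice is the exact and unique ground state. The proof combines a localized form of Hales' theorem on sphere packings with a three-body expansion that distinguishes between the close packings.
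\end{abstract}

\section{Introduction}\label{sec:intro}

Equal point charges in a uniform background of the opposite sign are expected to order, at zero temperature, on the body-centered cubic (BCC) lattice. The prediction goes back to Wigner and Fuchs \cite{wigner,fuchs}. Among Bravais lattices it was recently proved by Muratov and Novaga \cite{MN} (see also \cite{QCHL}), and Luo and Wei \cite{LW} extended it to three points per period cell. With no restriction on the competitors, the optimal Coulomb crystal is known in dimensions $8$ and $24$ \cite{CKMRV,PS} and in the plane \cite{openai,MS}. In three dimensions, the unrestricted results known to us concern interactions designed for the purpose. Examples are the band-limited potentials of S\"ut\H o \cite{suto} and the potentials with a three-body term of Flatley and Theil \cite{FT}. We refer to \cite{BL} for a survey.

The matter in white dwarfs and neutron star crusts contains nuclei of different charges. Its electrostatic energy is usually estimated by assigning to each ion a neutralizing ball of background \cite{salpeter}, which gives a rigorous lower bound \cite{LN}. Starting with Dyson \cite{dyson}, ground states of mixtures have been sought by comparing candidate structures numerically \cite{CF,kozhberov}. Muratov and Novaga propose the mixture problem in \cite[Sec.~7]{MN}. They expect the heavy ions to form a BCC lattice at strong charge contrast, and they point out that phase separation must also be considered.

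We determine the arrangement of the heavy ions at strong contrast, among all configurations, for an interval of compositions. In this interval the phases do not separate, and the crystal is not BCC but face-centered cubic (FCC).

Let $q=4\pi/3$. On a cubic torus of volume $V$, with background density $-1$, place $N\ge2$ heavy ions of charge $q$ and $N'$ light ions of charge $q/Z$, where $Z\ge1$ and $V=q(N+N'/Z)$. Let $G$ be the mean zero solution of $-\Delta G=\delta_0-1/V$, and let $M=\lim_{x\to0}(G(x)-(4\pi|x|)^{-1})$. The energy of charges $q_a$ at points $x_a$ is
\begin{equation}\label{eq:E}
 \EE=\sum_{a<b}q_aq_b\,G(x_a-x_b)+\frac M2\sum_a q_a^2 .
\end{equation}
We write $\langle\cdot\rangle_T$ for the average with weight $e^{-\EE/T}$ over all positions. For $T=0$ it denotes the value at an arbitrary minimizer. The composition is measured by
\[
 \phi=\frac{qN}{V}=\frac{ZN}{ZN+N'},
\]
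and $\pK=\pi/\sqrt{18}\approx0.7405$ is the Kepler density. For $\phi>\pK$ set
\[
 \ell=2(\pK/\phi)^{1/3},\qquad h=2-\ell,\qquad v_h=\ell^3/\sqrt2=q/\phi .
\]
The FCC lattice $F$ with nearest neighbor distance $\ell$ has volume $v_h$ per point, which is the volume per heavy ion.

Let $X\subset\R^3$ be the periodic set of heavy ions. The \emph{neighbors} of $x\in X$ are the other points of $X$ within distance $2.51$. If there are twelve of them, let $d(x)$ be the least $t$ such that displacements of size at most $t$ take them to the twelve nearest neighbors of $x$ in a congruent copy of $F$ through $x$. If this $t$ exceeds $1$, or if the number of neighbors is not twelve, set $d(x)=1$. Sums over $X$ are taken over one period cell.

\begin{theorem}\label{thm:main}
There are $\phi_1\in(\pK,1)$ and $C>0$ such that, for all $\phi\in(\pK,\phi_1]$, $Z\ge1$ and $T\ge0$,
\[
 \Bigl\langle\frac1N\sum_{x\in X}d(x)^2\Bigr\rangle_T
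 \le\frac{C}{(\phi-\pK)^5}\Bigl(Z^{-2/3}+ZT+N^{-1/3}\Bigr).
\]
The term $N^{-1/3}$ can be omitted if $N=4k^3$ for an integer $k$.
\end{theorem}

This follows from an exact result for the limit $Z=\infty$. Let $B(x)$ be the unit ball centered at $x$, and put
\[
 u(x)=\frac{(1-|x|)_+^2(2+|x|)}{6|x|},\qquad
 P(|x|)=q\,u(x)+\int_{B(x)}u,\qquad e_0=-\frac{2\pi}5 .
\]
The function $u$ is the potential of a heavy ion together with its ball of background: $-\Delta u=q\delta_0-\one_{B(0)}$. For a periodic set $X$, with $n_X=\sum_{x}\one_{B(x)}$ the number of balls covering a given point, define
\begin{equation}\label{eq:W}
 W(X)=\sum_{\{x,y\}\subset X}P(|x-y|)+\sup_{w\ge0}J_X(w),\qquad
 J_X(w)=\int\Bigl((n_X-1)w-\tfrac12|\nabla w|^2\Bigr).
\end{equation}
Here $w$ is periodic, and the sum and the integral are per period cell. We show in Sec.~\ref{sec:reduction} that $e_0N+W(X)$ is the least Coulomb energy of the heavy ions together with a nonnegative continuous distribution of light charge. Let $W_h$ be the value of $W$ per point of $F$.

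\begin{theorem}\label{thm:limit}
There are $h_0,c>0$ with the following property. For each $h\in(0,h_0]$ there is $p_h>0$ such that every periodic set $X$, with $N$ points in a period cell of arbitrary shape and volume $V$, satisfies
\begin{equation}\label{eq:limit}
 W(X)-NW_h+p_h(V-Nv_h)\ \ge\ c\,h^5\sum_{x\in X}d(x)^2 .
\end{equation}
In particular, $F$ is the only minimizer of $W/N$ at its density, up to isometries. Moreover, $W_h$ and $p_h$ are of exact order $h^{7/2}$ and $h^{5/2}$.
\end{theorem}

Set $W_*(\phi)=0$ for $\phi\le\pK$ and $W_*(\phi)=W_h$ for $\pK<\phi\le\phi_1$. Let $e_{\mathrm J}=\liminf_{N\to\infty}\min\EE/N$ for $N'=0$ be the ground state energy of the one-component system. By scaling, a state made of two pure phases has energy $e_{\mathrm J}+O(Z^{-2/3})$ per heavy ion.

\begin{corollary}\label{cor:phase}
Let $Z,N\to\infty$ while the composition tends to $\phi\in(0,1)$.
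\begin{enumerate}
\item[(i)] If $\phi\le\phi_1$, then $\min\EE/N\to e_0+W_*(\phi)<e_{\mathrm J}$. Thus phase separation is not optimal.
\item[(ii)] The ion-sphere value $e_0$ is the limit of $\min\EE/N$ if and only if $\phi\le\pK$.
\item[(iii)] For $\phi$ close to $1$, the BCC lattice has smaller $W/N$ than the FCC lattice. Thus the FCC phase ends before $\phi=1$.
\end{enumerate}
\end{corollary}

To our knowledge, these are the first crystallization results among all configurations for point charges in a uniform background in three dimensions. They do not settle Wigner's conjecture, which is the case $\phi=1$. The number $\phi_1$ is not explicit, and we prove nothing about the order of the light ions. At fixed $Z$ we obtain a small density of defects, not order of infinite range.

The mechanism is as follows. Each heavy ion expels the light ones from its unit ball, so that for $\phi\le\pK$ the heavy ions behave as hard spheres. Slightly above $\pK$ the balls must overlap. An overlap of width $h$ costs energy of order $h^{7/2}$, and this forces a close packing. All close packings have the same number of contacts. However, two contacts of the same ball repel each other at order $h^5$, with a kernel given by the Dirichlet-to-Neumann map of the ball, and this repulsion selects FCC.

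The splitting of the energy is that of Lieb and Narnhofer \cite{LN}. Screening by a charge of bounded density, and its relation to the obstacle problem, appear in \cite{BKR,LRY}. The separation of defects from an elastic region follows the general plan of \cite{theil,FT}. The global input is the theorem of Hales and Ferguson \cite{hales,FH,revision}, including its equality case. Their proof is computer-assisted; we need no further machine computation.

Sec.~\ref{sec:setup} collects basic facts, and Sec.~\ref{sec:reduction} relates $\EE$ to $W$. In Sec.~\ref{sec:local} we analyze a single contact and the interaction between contacts. In Sec.~\ref{sec:global} we bound the volume occupied by defects. The theorems are proved in Sec.~\ref{sec:proofs}, and Sec.~\ref{sec:future} lists open questions.

\section{Setup}\label{sec:setup}

Constants $c,C>0$ are absolute unless they carry an index, and $a\asymp b$ means $ca\le b\le Ca$. We always take $h$ small, and $o(\cdot)$ refers to $h\to0$. Passing to a sublattice of the periods multiplies $N$, $V$ and $W$ by the index; for the supremum in \eqref{eq:W}, average over translates and use concavity. In the proof of Theorem~\ref{thm:limit} we may therefore assume that all nonzero periods are long.

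We use standard facts on the obstacle problem \cite{KS,PSU}. If $qN<V$, then $J_X$ has a unique nonnegative maximizer $w$. It lies in $W^{2,r}$ for all $r<\infty$, and
\begin{equation}\label{eq:EL}
 \Delta w=(1-n_X)\one_{\{w>0\}},\qquad n_X\le1\ \text{a.e. on }\{w=0\},\qquad J_X(w)=\tfrac12\int|\nabla w|^2 .
\end{equation}
Deleting a point of $X$ does not increase $\sup_{w\ge0} J_X$.

The function $P$ vanishes for $r\ge2$. For $1\le r\le2$, $(rP)''/r$ is the volume $\pi(4+r)(2-r)^2/12$ of the intersection of two unit balls at distance $r$. Integrating gives
\begin{equation}\label{eq:P}
 P(r)=\frac{\pi(2-r)^4(r^2+8r+10)}{360\,r}\qquad(1\le r\le2).
\end{equation}
Hence $P$ is convex on $[2-c,\infty)$, $P(\ell)=O(h^4)$ and $P'(\ell)=O(h^3)$. Also $P(r)\ge c(2-r)_+^4$ for all $r>0$.

A \emph{close packing} is a stacking of triangular layers, each lying in the holes of the previous one. Its \emph{spacing} is the nearest neighbor distance. It divides space, face to face, into regular tetrahedra and octahedra, called \emph{cells}. Each point belongs to eight tetrahedra and six octahedra, and each edge to two of each. The twelve neighbors of a point form one of two \emph{patterns}, that of FCC (a \emph{cubic} point) or that of the hexagonal close packing (a \emph{hexagonal} point). Conversely, a packing in which every point has one of these patterns is a close packing \cite[Sec.~1.3]{DSP}, and it is FCC where all points are cubic.

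An \emph{edge} of a general set $X$ is a pair $e$ of neighbors; we write $|e|$ for its length and $s_e=|e|-\ell$. We say that $X$ is \emph{$\eta$-close} to $Y$ on a ball if a bijection between subsets of $X$ and $Y$, which contain all their points in the ball, moves each point by at most $\eta$. Regular tetrahedra and octahedra are infinitesimally rigid, and cells are glued along triangles. This gives the following two facts, for a small absolute $\eta>0$ that we now fix.

\begin{description}
\item[\textnormal{(R1)}] Let $X$ be $\eta$-close on $B(x,30)$ to a close packing $Y$ of spacing $\ell$, and let $|s_e|\le s$ for all edges in this ball. Then $X$ is $Cs$-close on $B(x,20)$ to a congruent copy of $Y$.
\item[\textnormal{(R2)}] Let a linear functional of the displacements of the points of $Y\cap B(x,10)$ vanish on infinitesimal rigid motions. Then it is a combination of the linearized lengths of the edges in $B(x,20)$, with coefficients bounded by $C$ times its norm.
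\end{description}

\section{Reduction to an obstacle problem}\label{sec:reduction}

Write $q_a=qR_a^3$, $B_a=B(x_a,R_a)$ and $u_a=R_a^2u((\cdot-x_a)/R_a)$, regarded as functions on a torus whose nonzero periods are longer than $2$. We also allow a bounded charge density $f\ge0$, with $\sum q_a+\int f=V$, and put
\[
 \EE_f=\EE+\sum_aq_a(G*f)(x_a)+\tfrac12\int f\,G*f .
\]

\begin{lemma}\label{lem:identity}
If $-\Delta\psi=\sum_a\one_{B_a}+f-1$, then
\[
 \EE_f=e_0\sum_aR_a^5+\frac12\sum_{a\ne b}\Bigl(q_au_b(x_a)+\int_{B_b}u_a\Bigr)+\sum_a\int fu_a+\frac12\int|\nabla\psi|^2 .
\]
\end{lemma}

\begin{proof}
Let $\bar u_a=\int u_a=qR_a^5/10$. Then $G*\one_{B_a}=q_aG(\cdot-x_a)-u_a+\bar u_a/V$. Insert this in $\int|\nabla\psi|^2=\int\varrho\,G*\varrho$, where $\varrho=\sum\one_{B_a}+f$. For the diagonal terms use $u_a=q_a/(4\pi|x-x_a|)-R_a^2/2+o(1)$ as $x\to x_a$. By neutrality, the terms containing $1/V$ add up to $2\sum\bar u_a$. We obtain
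\[
 \int|\nabla\psi|^2=2\EE_f-\sum_{a\ne b}\Bigl(q_au_b(x_a)+\int_{B_b}u_a\Bigr)-2\sum_a\int fu_a+\sum_a\Bigl(\frac{q_aR_a^2}2+\bar u_a\Bigr).
\]
The last summand equals $-2e_0R_a^5$.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $X$ be the set of heavy ions.
\begin{enumerate}
\item[(i)] For all positions of the light ions, $\EE\ge e_0N+W(X)-CVZ^{-2/3}$. If $N'=0$, then $\EE=e_0N+W(X)$.
\item[(ii)] If $N'\ge1$, there is a set $\mathsf A$ of volume $V-qN$, disjoint from the balls $B(x)$, with the following property. If the light ions are independent and uniformly distributed in $\mathsf A$, then the mean of $\EE$ is at most $e_0N+W(X)+CV/Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
For every $w\ge0$ we have
\[
 \tfrac12\int|\nabla\psi|^2\ge\int\bigl(\nabla\psi\cdot\nabla w-\tfrac12|\nabla w|^2\bigr)\ge J_X(w).
\]
The remaining terms of Lemma~\ref{lem:identity} that involve light ions or $f$ are nonnegative, except for $e_0N'Z^{-5/3}\ge-CVZ^{-2/3}$. This proves the inequality in (i). If $N'=0$ and $f=0$, the choice $w=\psi-\min\psi$ gives equality.

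For (ii), let $w$ maximize $J_X$, and put $\mathsf A=\{w=0,\ n_X=0\}$ and $f=\one_{\mathsf A}$. By \eqref{eq:EL}, $-\Delta w=n_X+f-1$, so $|\mathsf A|=V-qN$. Lemma~\ref{lem:identity}, applied to the heavy ions and $f$, gives $\EE_f=e_0N+W(X)$. The mean of $\EE$ equals
\[
 \EE_f-\frac1{2N'}\int f\,G*f+\frac{MN'q^2}{2Z^2}.
\]
The integral is nonnegative, and $|M|\le CV^{-1/3}$ by scaling.
\end{proof}

\section{Local analysis at the close packings}\label{sec:local}

Since $W$ is a supremum, lower bounds come from test functions. We assemble one from the solution for two balls, which we study first.

Let $B_\pm=B(x_\pm)$ with $x_\pm=(0,0,\pm\ell/2)$. The lens $K=B_+\cap B_-$ has radius $\asymp h^{1/2}$, thickness $h$ and volume $\asymp h^2$. Let $\omega$ be the maximizer of
\[
 \int_{\R^3}\Bigl((\one_{B_+}+\one_{B_-}-1)w-\tfrac12|\nabla w|^2\Bigr)
\]
among $w\ge0$ in $\dot H^1(\R^3)$. It exists by Sobolev's inequality and is unique, so it has all the symmetries of the pair of balls. As in \eqref{eq:EL},
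\[
 \Delta\omega=\one_S-\one_K,\qquad S=\{\omega>0\}\setminus(B_+\cup B_-).
\]

\begin{lemma}\label{lem:contact}
The function $\omega$ vanishes at distance greater than $Ch^{3/4}$ from $B_+\cup B_-$. Moreover $|S|=|K|$ and
\[
 D:=\int|\nabla\omega|^2\asymp h^{7/2},\qquad \mu:=\int_{\partial B_+}\omega\asymp h^{5/2}.
\]
For each $\rho>0$, all $h\le h(\rho)$ and all $|x|\ge\rho$,
\begin{equation}\label{eq:far}
 |\nabla\omega(x)|\le C_\rho h^{5/2},\qquad
 \omega(x)\le C_\rho h^{5/2}\Bigl(C_\rho h^{5/2}+1-\min_\pm|x-x_\pm|\Bigr)_+ .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the energy.} Since $-\Delta\omega\le\one_K$, $\omega$ is bounded by the Newtonian potential of $K$. Thus $\omega\le Ch^{3/2}$. If $\omega(x)>0$ and $B(x,r)$ misses both balls, then $\sup_{B(x,r)}\omega\ge r^2/6$ by the usual nondegeneracy estimate. This gives the first claim, and then $\int\Delta\omega=0$ gives $|S|=|K|$. Next,
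\begin{equation}\label{eq:D}
 D+\int_S\omega=\int_K\omega\le Ch^{7/2}.
\end{equation}
The maximum of the functional is $D/2$. The ball $B(0,h^{1/2}/2)$ lies in $B_+\cup B_-$. A bump of height $ch^{3/2}$ supported in it shows that $D\ge ch^{7/2}$.

\emph{Step 2: the trace.} Let $\mathbb A=\{1<|x-x_+|<1+h\}$. Integration along radii gives, for $g\ge0$ and $1\le r\le1+h$,
\begin{equation}\label{eq:trace}
 \int_{\partial B(x_+,r)}g\le\frac Ch\int_{\mathbb A}g+C\int_{\mathbb A}|\nabla g| .
\end{equation}
The set $\mathbb A\cap\{\omega>0\}$ lies in $S\cup(\mathbb A\cap B_-)$, which has volume $O(h^2)$. Hence $\mu\le Ch^{5/2}+ChD^{1/2}\le Ch^{5/2}$. Conversely, the radial segment from a point of $K$ out to $\partial B_+$ stays in $K$ and has length at most $h$. Therefore
\[
 ch^{7/2}\le\int_K\omega\le h\mu+Ch\int_K|\nabla\omega|\le h\mu+Ch^{15/4},
\]
and $\mu\ge ch^{5/2}$.

\emph{Step 3: away from the contact.} Green's formula gives
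\[
 \int_{B_+}\omega=\frac\mu3+\frac16\int_K\bigl(1-|x-x_+|^2\bigr)dx\le Ch^{5/2}.
\]
With \eqref{eq:D} we get $\|\omega\|_{L^1}\le Ch^{5/2}$. As $\omega$ is subharmonic outside $K$, it follows that $\omega\le C_\rho h^{5/2}$ outside $B(0,\rho/4)$.

Let $\xi\in\partial B_\pm$ with $|\xi|\ge\rho/2$. For $r=c\rho^2$ there is a ball $B(y,r)$ that touches $B_+\cup B_-$ from outside at $\xi$, with $B(y,2r)$ disjoint from $B(0,\rho/4)$. Let $b$ be the $C^{1,1}$ function, radial about $y$, that vanishes on $B(y,r-t)$, has $\Delta b=1$ for $r-t<|x-y|<r$, and is harmonic for $|x-y|>r$. Then $b\le Ct(|x-y|-r+t)_+$, and $b\ge crt$ on $\partial B(y,2r)$. Choose $t=C_\rho h^{5/2}$ so that $b\ge\omega$ on that sphere. On $\{\omega>b\}\cap B(y,2r)$ we have $\Delta\omega\ge\Delta b$, so this set is empty.

This gives the second bound in \eqref{eq:far} at points of depth at most $r$ in the balls, and outside them. At deeper points it follows from $\omega\le C_\rho h^{5/2}$. The gradient bound follows from the second bound for $\rho/2$ and interior estimates. At depth less than $2t$, use $|\Delta\omega|\le1$ on a ball of radius $t$. At greater depth, use harmonicity on a ball of radius comparable to the smaller of the depth and $\rho$.
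\end{proof}

In particular,
\begin{equation}\label{eq:H2}
 \|\Delta\omega\|_{L^1}+\|\omega\|_{H^2}^2\le Ch^2 .
\end{equation}
For an edge $e$, let $\omega_e,S_e,K_e$ be the images of $\omega,S,K$ under a rigid motion that takes $0$ to the midpoint of $e$ and the third axis to the line of $e$. For $e'\ne e$ and $y\notin e$, define
\[
 I(e,e')=-\int\nabla\omega_e\cdot\nabla\omega_{e'},\qquad I(e,y)=\int_{B(y)}\omega_e .
\]

\begin{lemma}\label{lem:three}
Consider a close packing of spacing $\ell$. If $e,e'$ leave a common point in the unit directions $\xi,\xi'$, then
\[
 I(e,e')=\frac{\mu^2}{2\pi|\xi-\xi'|^3}+o(h^5).
\]
If $e,e'$ are disjoint, then $I(e,e')=o(h^5)$. Also $I(e,y)=o(h^5)$.
\end{lemma}

\begin{proof}
Midpoints of distinct edges are at least $\ell/2$ apart. So at each point, \eqref{eq:far} with $\rho=1/4$ applies to one of $\omega_e,\omega_{e'}$. It also applies to $\omega_e$ on $B(y)$. There $\omega_e\le Ch^{7/2}$, because overlaps have width $h$, and $\omega_e>0$ only on a set of volume $O(h^2)$. Hence $I(e,y)=O(h^{11/2})$.

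Outside the ball of a common endpoint, if there is one, the set $\{\omega_e>0,\ \omega_{e'}>0\}$ is covered by $S_e$, $S_{e'}$ and a few lenses. It has volume $O(h^2)$ and contributes $O(h^{5/2}\cdot h\cdot D^{1/2})=O(h^{21/4})$ to $I(e,e')$.

In the common ball $B$ write $\omega_e=H+H_0$, where $H\ge0$ is harmonic and $H_0$ vanishes on $\partial B$. Write $\omega_{e'}=H'+H_0'$ in the same way. The mixed terms vanish, and
\[
 0\le\int_B\nabla H_0\cdot\nabla H_0'=\int_{K_{e'}}H_0\le\int_{K_{e'}}\omega_e=O(h^{11/2}).
\]
Let $g,g'$ be the boundary values of $H,H'$. Differentiating the Poisson kernel gives the Douglas formula
\[
 \int_B\nabla H\cdot\nabla H'=\mathcal Q(g,g'):=\frac1{4\pi}\iint_{\partial B\times\partial B}\frac{(g(a)-g(b))(g'(a)-g'(b))}{|a-b|^3}\,da\,db .
\]
Fix a small $\rho$. With a smooth cutoff write $g=g_1+g_2$, where $g_1\ge0$ is supported within $2\rho$ of $\xi$ and $g_2$ vanishes within $\rho$ of $\xi$. Split $g'$ likewise. By \eqref{eq:far}, $|g_2|\le C_\rho h^5$ and $|\nabla g_2|\le C_\rho h^{5/2}$, so $\mathcal Q(g_2,g_2)\le C_\rho h^{15/2}$. Since $\mathcal Q(g,g)\le D$, replacing $g,g'$ by $g_1,g_1'$ changes $\mathcal Q$ by at most $C_\rho h^{11/2}$. The supports of $g_1$ and $g_1'$ are disjoint, and each has integral $\mu(1+o(1))$. Hence
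\[
 \mathcal Q(g_1,g_1')=-\frac1{2\pi}\iint\frac{g_1(a)g_1'(b)}{|a-b|^3}\,da\,db=-\frac{\mu^2(1+O(\rho)+o(1))}{2\pi|\xi-\xi'|^3}.
\]
Let $h\to0$ and then $\rho\to0$.
\end{proof}

Let $\Sigma_{\mathrm c}$ and $\Sigma_{\mathrm h}$ be the sums of $|\xi-\xi'|^{-3}$ over the $66$ pairs of directions at a cubic and at a hexagonal point. The multiplicities of $|\xi-\xi'|^2$ are
\[
 \begin{array}{l|cccccc}
 &1&2&8/3&3&11/3&4\\\hline
 \text{cubic}&24&12&0&24&0&6\\
 \text{hexagonal}&24&12&3&18&6&3
 \end{array}
\]
and therefore
\begin{equation}\label{eq:gap}
 \Sigma_{\mathrm h}-\Sigma_{\mathrm c}=3\bigl(\tfrac38\bigr)^{3/2}+6\bigl(\tfrac3{11}\bigr)^{3/2}-\tfrac2{\sqrt3}-\tfrac38>0.013 .
\end{equation}

To obtain an exact result, the test function must equal the maximizer $w_F$ of $J_F$ when $X=F$. Let $\Omega=\sum_e\omega_e$, summed over all edges of $F$, and put
\[
 z=w_F-\Omega,\qquad m=n_F+\Delta\Omega=\one_{\{n_F\ge1\}}+\sum_e\one_{S_e}.
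\]

\begin{lemma}\label{lem:corrector}
We have $z\ge0$ and, with norms taken over a period cell,
\[
 \|z\|_{H^1}\le Ch^3,\qquad \int z(m-1)=\int|\nabla z|^2,\qquad \int_{\partial B(0)}z\le Ch^{7/2},\qquad \|\Delta z\|_{L^1}+\|\Delta z\|_{L^2}^2\le Ch^2 .
\]
\end{lemma}

\begin{proof}
On $\{\Omega>w_F\}$ we have $m\ge1$, so $\Delta\Omega\ge1-n_F\ge\Delta w_F$. Thus $(\Omega-w_F)_+$ is subharmonic and periodic, hence constant. It vanishes at the center of an octahedron, and so $z\ge0$.

With $f=\one_{\{w_F=0,\,n_F=0\}}$ we have $\Delta z=1-f-m$. Where $f=1$, both $z$ and $m$ vanish. Multiplying by $z$ gives the stated identity, which we write as
\[
 E:=\int|\nabla z|^2+\int_{\{m=0\}}z=\int z\,(m-1)_+ .
\]
A point with $m\ge2$ lies in some $S_e$ and is at distance at least $1/4$ from the midpoint of that $e$. By \eqref{eq:far} it lies in a shell $1\le|\cdot-x|\le1+Ch^{5/2}$ with $x\in F$. Hence $E\le Ch^{5/2}\Theta$, where $\Theta=\sup_{1\le r\le1+h}\int_{\partial B(0,r)}z$.

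We estimate $\Theta$ by \eqref{eq:trace}, centered at $0$. The shell $\mathbb A$ has volume $O(h)$, and $\mathbb A\setminus\{m=0\}$ has volume $O(h^2)$. The set $\{m=0\}$ contains a ball of fixed radius, so $\|z\|_{L^6}\le C(E^{1/2}+E)$. Therefore
\[
 \Theta\le\frac Ch\Bigl(E+h^{5/3}\|z\|_{L^6}\Bigr)+Ch^{1/2}E^{1/2}\le C\bigl(h^{-1}E+h^{1/2}E^{1/2}\bigr).
\]
The two inequalities give $E\le Ch^6$ and $\Theta\le Ch^{7/2}$. Finally, $\Delta z$ is bounded and has mean zero, and its negative part $(m-1)_+$ has integral $O(h^{5/2})$.
\end{proof}

Choose a smooth $\chi\ge0$, supported in $B(0,2)$ and invariant under the point group of $F$, whose translates by $F$ sum to $1$. Its derivatives can be bounded uniformly in $h$. Put $\zeta=\chi z$. By Lemma~\ref{lem:corrector}, $\zeta$ satisfies \eqref{eq:H2} and $\|\zeta\|_{H^1}\le Ch^3$.

If the neighbors of $x\in X$ are close to the cubic pattern, let $U_x\in O(3)$ be the least squares fit of the pattern of $F$ to them. Set $\zeta_x=\zeta(U_x^{-1}(\cdot-x))$. The matrix $U_x$ is defined up to the point group and depends smoothly on the positions, so $\zeta_x$ is well defined.

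We let the amplitude of $\omega_e$ respond to the length of $e$, through the factor
\[
 \lambda_e=1-\kappa\tanh(s_e/h),
\]
where $\kappa\in(0,1)$ is a small absolute constant. Let $a(r)$ be the integral of $\omega$ against $\one_{B((0,0,r/2))}+\one_{B((0,0,-r/2))}-1$, and define
\[
 A(|e|)=P(|e|)+\lambda_ea(|e|)-\tfrac12\lambda_e^2D .
\]
From now on
\begin{equation}\label{eq:scales}
 \tau=h^{3/5},\qquad\eps=h^{11/20},\qquad\text{so that}\quad h\ll\tau\ll\eps\ll h^{1/2}.
\end{equation}

\begin{proposition}\label{prop:taylor}
\textup{(i)} We have $A(\ell)\asymp h^{7/2}$, $-A'(\ell)\asymp h^{5/2}$ and
\[
 A(\ell+s)\ge A(\ell)+A'(\ell)s+c\,h^{39/20}s^2\qquad(|s|\le\eps).
\]
\textup{(ii)} Displace the points of a close packing $Y$ of spacing $\ell$ by at most $\delta\le c$. Consider the quantities
\[
 \lambda_e\lambda_{e'}I(e,e'),\quad \lambda_eI(e,y),\quad \int_{B(y)}\zeta_x,\quad \lambda_e\int\nabla\zeta_x\cdot\nabla\omega_e,\quad \int\nabla\zeta_x\cdot\nabla\zeta_{x'},
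\]
where $Y$ is assumed to be FCC on $B(x,10)$ for those containing $\zeta_x$. Each has a differential of norm $O(h^{7/2})$ at $Y$, and differs from its first order Taylor polynomial by $O(h^2\delta^2)$.
\end{proposition}

\begin{proof}
\emph{Step 1: second derivatives.} Let $g,g'$ be rigidly moved copies of $\omega$ or $\zeta$. A Killing field $L$ is skew-adjoint for the Dirichlet form. So the second derivative of $\int\nabla g\cdot\nabla g'$ along the motion of $g$ generated by $L$ is $-\int\nabla Lg\cdot\nabla Lg'$, which is $O(h^2)$ by \eqref{eq:H2}. Next, $\int_{B(y)}g=\int\mathcal N(\cdot-y)\Delta g$, where $\mathcal N$ is the radial solution of $\Delta\mathcal N=\one_{B(0)}$. Since $\mathcal N\in C^{1,1}$, this integral also has second derivatives $O(\|\Delta g\|_{L^1})=O(h^2)$.

\emph{Step 2: proof of} (i). We have $a(\ell)=D$ and $a'(\ell)=\int_{\partial B_+}\omega\,\nu_3$, with $\nu$ the outer normal. By \eqref{eq:far} this integral is concentrated near the contact, so $-a'(\ell)\asymp\mu$. By Step 1, with $s=s_e$,
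\[
 \lambda_ea(\ell+s)-\tfrac12\lambda_e^2D=\tfrac12D+a'(\ell)s+(\lambda_e-1)a'(\ell)s-\tfrac12(\lambda_e-1)^2D+O(h^2s^2).
\]
Put $t=\tanh(|s|/h)$, so that $c|s|/\eps\le t\le|s|/h$. The third term is at least $c\kappa h^{5/2}|s|t$. The fourth is at least $-C\kappa^2h^{5/2}|s|t$. For small $\kappa$ their sum is at least $ch^{5/2}s^2/\eps=ch^{39/20}s^2$, which absorbs the error. The properties of $P$ listed after \eqref{eq:P} complete the proof of (i).

\emph{Step 3: first derivatives at $Y$.} A derivative of $I(e,e')$ is bounded by $C\int|\nabla\omega_e||\Delta\omega_{e'}|$. At distance at least $1/4$ from the midpoint of $e$, this integral is $O(h^{9/2})$ by \eqref{eq:far}. Closer to the midpoint, $\Delta\omega_{e'}$ is supported in spherical shells of thickness $Ch^{5/2}$. The trace theorem bounds that part by $Ch^{5/2}\|\omega\|_{H^2}\le Ch^{7/2}$.

A derivative of $I(e,y)$ is at most $C\int_{B(y)}|\nabla\omega_e|=O(h^{9/2})$. A derivative of $\int_{B(y)}\zeta_x$ is at most $C\int_{\partial B(y)}\zeta_x=O(h^{7/2})$, by Lemma~\ref{lem:corrector}. The derivatives of the last two integrals are $O(h^3\cdot h)$, by the $H^1$ bound on $\zeta$ and \eqref{eq:H2}.

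\emph{Step 4: the factors $\lambda$.} Each integral multiplied by such factors has value $O(h^{19/4})$ at $Y$, by Lemma~\ref{lem:three} or by the Cauchy--Schwarz inequality. The factor is bounded, differs from $1$ by $O(\delta/h)$, and differs from its linearization by $O(\delta^2/h^2)$. It therefore adds $O(h^{15/4})$ to the differential, and $O(h^{11/4}\delta^2+h^{5/2}\delta^2+h^2\delta^2)$ to the remainder.
\end{proof}

\section{The global comparison}\label{sec:global}

The density bound in the Kepler conjecture is not enough here. We need a volume inequality that is exact to first order in the strain and charges a definite amount for each defect. We derive it from the local form of Hales' theorem.

A \emph{packing} is a set with mutual distances at least $2$. It is \emph{saturated} if no point can be added. Ferguson and Hales assign a score $\sigma(x)$ to each point of a saturated packing. Put
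\[
 \doct=\frac{\pi-4\arctan(\sqrt2/5)}{\sqrt8},\qquad \pt=4\arctan\frac{\sqrt2}5-\frac\pi3,\qquad \gamma(x)=\frac{8\,\pt-\sigma(x)}{4\doct}.
\]
For a polyhedron $Q$, let $\Gamma(Q)$ be one third of the sum of its solid angles, minus $\doct|Q|$. For the regular tetrahedron and octahedron of edge $2$, $\Gamma$ equals $\pt$ and $0$. We use three properties of the score. Formula numbers refer to \cite{FH}; the published account is \cite{hales}, with the corrections in \cite{revision}.

\begin{description}
\item[\textnormal{(K1)}] For a periodic saturated packing, $\sum_x\gamma(x)=V-4\sqrt2\,N$. This is the identity in the proof of \cite[Prop.~3.14]{FH}.

\item[\textnormal{(K2)}] We have $\gamma\ge0$. For each $\eta'>0$, $\gamma(x)\ge c_{\eta'}>0$ unless the neighbors of $x$ are $\eta'$-close to one of the two patterns of spacing $2$. Indeed, by \cite[Sec.~1]{hales}, $\sigma$ is a continuous function on the compact space of decomposition stars. Its maximum is $8\,\pt$, and the neighbors form one of the two patterns at every maximizer.

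\item[\textnormal{(K3)}] If the neighbors of $x$ are close enough to a pattern, then $\sigma(x)$ is the sum of $\Gamma(Q)$ over the eight tetrahedra at $x$ and of the scores of six quad clusters. Each of these six scores is nonpositive \cite[(3.12) and Lemma~3.13]{FH}. Where the packing is close to a close packing, each quad cluster lies in an octahedron $Q$, and the scores of the six quad clusters in $Q$ add up to $4\Gamma(Q)$.
\end{description}

The last assertion is read off from the definitions. If $Q$ is cut into four quarters, it is \cite[(3.9)]{FH}. Otherwise the $V$-cells of the six vertices partition $Q$, and it is \cite[(3.10)]{FH}.

Now let $X$ be periodic, with mutual distances at least $2-\tau$. Then $s_e\ge-\tau$ for every edge. Call $x\in X$ \emph{regular} if $X$ is $\eta$-close on $B(x,30)$ to a close packing of spacing $\ell$, and $s_e\le\eps$ for all edges in this ball. Near a regular point, $X$ inherits cells from the close packing, and the point is either cubic or hexagonal. Let $\Ni$ be the number of irregular points per period cell. Let $\cC$ be the set of cells with only regular vertices, and $\cA$ the set of edges that lie in four cells of $\cC$.

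\begin{proposition}\label{prop:volume}
For small $h$,
\[
 V-Nv_h\ \ge\ \frac{\ell^2}{2\sqrt2}\sum_{e\in\cA}s_e-C\sum_{e\in\cA}s_e^2+c\,\eps\Ni .
\]
\end{proposition}

\begin{proof}
Let $\theta=2/(2-\tau)$. Then $\theta X$ is a packing. Complete it to a periodic saturated packing $X'$ by adding $N_+$ points per period cell. No point is added within distance $20$ of a regular point, since a close packing of spacing $2$ has covering radius $\sqrt2<2$.

\emph{Step 1: regular points.} Let $Q_r$ be the regular cell of edge $r$ of the same type as $Q$. The shape of a nearly regular cell is a smooth function of its edge lengths. By symmetry and homogeneity,
\begin{equation}\label{eq:vol}
 |Q|-|Q_\ell|=\frac{3|Q_\ell|}{k\ell}\sum_{e\subset Q}s_e+O\Bigl(\sum_{e\subset Q}s_e^2\Bigr),
\end{equation}
where $k$ is the number of edges. The sum of the solid angles equals twice the sum of the dihedral angles, up to a constant. It is scale invariant, and by Schl\"afli's formula it is stationary at a regular cell. Two things follow. First, a nearly regular tetrahedron with all edges at least $2$ satisfies
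\begin{equation}\label{eq:tet}
 \pt-\Gamma(Q)\ge c\sum_{e\subset Q}(|e|-2).
\end{equation}
Second, for $Q\in\cC$,
\begin{equation}\label{eq:cell}
 \frac{\Gamma(Q_2)-\Gamma(\theta Q)}{\doct}=\theta^3|Q|-|Q_2|+O\Bigl(\sum_{e\subset Q}s_e^2\Bigr).
\end{equation}
By (K3) and \eqref{eq:tet}, the value of $\gamma$ at a regular point is a sum of nonnegative terms, one for each cell at that point. For $Q\in\cC$, the terms at the vertices of $Q$ add up to the left side of \eqref{eq:cell}.

\emph{Step 2: irregular points.} There are $R$ and $\eta'$ with the following property. If all points of a packing within distance $R$ of one of its points have neighbors $\eta'$-close to a pattern, then the packing is $\eta/2$-close to a close packing within distance $40$ of that point. Otherwise, letting $R\to\infty$ and $\eta'\to0$, we would obtain in the limit a packing with exact patterns that is not a close packing. We take $R\ge50$, and $\eta'$ so small that (K3) and \eqref{eq:tet} apply.

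Let $x$ be irregular, and suppose that no added point lies within distance $R$ of $\theta x$. We claim that $\gamma(\theta y)\ge c\eps$ for some irregular $y$ with $|y-x|\le R$. Suppose first that the neighbors of some such point $\theta y$ are not $\eta'$-close to a pattern. Then $\gamma(\theta y)\ge c$ by (K2), and $y$ is irregular by (R1). In the remaining case, $X$ is $\eta$-close to a close packing on $B(x,30)$, so some edge $e$ in this ball has $s_e>\eps$. An endpoint $y$ of $e$ is irregular. The edge $\theta e$ has length at least $2+\eps/2$ and lies in a tetrahedron at $\theta y$. Hence $\gamma(\theta y)\ge c\eps$ by (K3) and \eqref{eq:tet}.

Thus the irregular points contribute at least $c\eps(\Ni-CN_+)$ to $\sum\gamma$.

\emph{Step 3: summation.} By (K1), $\sum\gamma=\theta^3V-4\sqrt2(N+N_+)$. The term $4\sqrt2N_+$ absorbs $C\eps N_+$, so Steps 1 and 2 give
\[
 \theta^3V-4\sqrt2N\ge\sum_{Q\in\cC}\Bigl(\theta^3|Q|-|Q_2|-C\sum_{e\subset Q}s_e^2\Bigr)+c\eps\Ni .
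\]
Put $\beta=(2/\ell)^3$, so that $|Q_2|=\beta|Q_\ell|$ and $4\sqrt2=\beta v_h$. Rearranging,
\[
 \theta^3\Bigl(V-Nv_h-\sum_{\cC}(|Q|-|Q_\ell|)\Bigr)\ge(\beta-\theta^3)\Bigl(Nv_h-\sum_{\cC}|Q_\ell|\Bigr)-C\sum_{\cC}\sum_{e\subset Q}s_e^2+c\eps\Ni .
\]
The volume $v_h$ is that of two tetrahedra and one octahedron. Counting cells by their vertices gives $|Nv_h-\sum_{\cC}|Q_\ell||\le C\Ni$. Also $|\beta-\theta^3|\le C\tau$.

Now insert \eqref{eq:vol}. For an edge in $\cA$, the coefficients of $s_e$ from its four cells add up to $\ell^2/(2\sqrt2)$. There are at most $C\Ni$ other edges in cells of $\cC$. Each has a positive coefficient and $-\tau\le s_e\le\eps$, so it contributes at least $-C(\tau+\eps^2)$. Since $\tau+\eps^2\ll\eps$, the proposition follows.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
In Steps 1--3 we assume that all distances in $X$ are at least $2-\tau$. We use the notation of Sec.~\ref{sec:global}, and let $\Nh$ be the number of regular hexagonal points per period cell.

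\emph{Step 1: the test function.} Let $X_{\mathrm c}$ be the set of $x\in X$ such that all points within distance $30$ of $x$ are regular and cubic. Take
\[
 w=\sum_{e}\lambda_e\omega_e+\sum_{x}\zeta_x\ \ge\ 0,
\]
where $e$ runs over all edges in $\cA$ and $x$ over all points of $X_{\mathrm c}$. Expanding $J_X(w)$, and discarding the terms $P\ge0$ of pairs outside $\cA$, we get
\begin{equation}\label{eq:expand}
 W(X)\ge\sum_{e\in\cA}A(|e|)+\sum_{x\in X}\cR_x .
\end{equation}
Here, with all edges taken in $\cA$ and the first sum over unordered pairs,
\begin{align*}
 \cR_x={}&\sum_{e\cap e'=\{x\}}\lambda_e\lambda_{e'}I(e,e')
 +\frac12\sum_{e\ni x}\lambda_e\Bigl(\sum_{y\notin e}I(e,y)+\frac12\sum_{e'\cap e=\emptyset}\lambda_{e'}I(e,e')\Bigr)\\
 &+\one_{X_{\mathrm c}}(x)\Bigl(\int(n_X-1)\zeta_x-\sum_e\lambda_e\int\nabla\zeta_x\cdot\nabla\omega_e-\frac12\sum_{x'\in X_{\mathrm c}}\int\nabla\zeta_x\cdot\nabla\zeta_{x'}\Bigr).
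\end{align*}
The term $\cR_x$ vanishes for irregular $x$. For given $\cA$ and $X_{\mathrm c}$, it depends only on the points in $B(x,10)$.

For $X=F$ we have $w=w_F$, and \eqref{eq:expand} is an equality. If $\cR^F$ denotes the value of $\cR_x$ in this case, then
\begin{equation}\label{eq:Wh}
 W_h=6A(\ell)+\cR^F .
\end{equation}
When $X$ coincides near $x\in X_{\mathrm c}$ with a copy of $F$, the first two terms in the second line of $\cR_x$ add up to $\int z(m-1)$. So that line is $O(h^6)$ by Lemma~\ref{lem:corrector}. Lemma~\ref{lem:three} now gives $\cR^F=\mu^2\Sigma_{\mathrm c}/(2\pi)+o(h^5)$. In particular, $W_h\asymp h^{7/2}$.

\emph{Step 2: the terms $\cR_x$.} For regular $x$, let $\bar s_x\le\eps$ be the maximum of $|s_e|$ over the edges in $B(x,30)$. By (R1), $X$ is $C\bar s_x$-close on $B(x,20)$ to a close packing $Y_x$. We expand $\cR_x$ at $Y_x$ by Proposition~\ref{prop:taylor}(ii). Call $x$ \emph{deep} if all points within distance $100$ are regular, and \emph{pure} if all of these are also cubic.

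There are at most $C\Ni$ points that are not deep. For each of them,
\[
 |\cR_x-\cR^F|\le C(h^5+h^{7/2}\eps+h^2\eps^2)\le Ch^{31/10}.
\]

There are at most $C\Nh$ deep points that are not pure. For such a point, the value of $\cR_x$ at $Y_x$ is $\mu^2\Sigma/(2\pi)+o(h^5)$, where $\Sigma$ is $\Sigma_{\mathrm c}$ or $\Sigma_{\mathrm h}$ according to the type of $x$. For the linear term we use
\begin{equation}\label{eq:young}
 h^{7/2}|s|\le h^{5+1/40}+h^{2-1/40}s^2 .
\end{equation}
Together with \eqref{eq:gap} and $\mu\asymp h^{5/2}$, this gives
\[
 \cR_x\ge\cR^F+ch^5\,\one_{\{x\text{ hexagonal}\}}-o(h^5)-Ch^{2-1/40}\bar s_x^2 .
\]

For a pure point, $\cR_x$ is always the same function of the displaced FCC neighborhood. This function is invariant under rigid motions and under the point group of $F$. By (R2),
\[
 \cR_x=\cR^F+\sum_{e\subset B(x,20)}\alpha_{x,e}s_e+O(h^2\bar s_x^2),\qquad|\alpha_{x,e}|\le Ch^{7/2}.
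\]
After averaging over the point group, the coefficient $\alpha_{x,e}$ depends only on the position of $e$ relative to $x$ in $F$, up to symmetry. The space group of $F$ is transitive on edges. Hence $\sum_{x\text{ pure}}\alpha_{x,e}$ has the same value $\alpha=O(h^{7/2})$ for every edge such that all points within distance $25$ of it are pure. There are at most $C(\Ni+\Nh)$ other edges in $\cA$. For these, we replace the coefficient by $\alpha$ and bound the error by \eqref{eq:young}.

The sum of $\bar s_x^2$ over deep points is at most $C\sum_{\cA}s_e^2$. At least $\Nh-C\Ni$ hexagonal points are deep. Altogether, for small $h$,
\begin{equation}\label{eq:Rsum}
 \sum_x\cR_x\ge N\cR^F+\alpha\sum_{\cA}s_e+ch^5\Nh-Ch^{2-1/40}\sum_{\cA}s_e^2-Ch^{31/10}\Ni .
\end{equation}

\emph{Step 3: the choice of the pressure.} The set $\cA$ has at least $6N-C\Ni$ edges per period cell. Combining \eqref{eq:expand}, \eqref{eq:Wh}, \eqref{eq:Rsum} and Proposition~\ref{prop:taylor}(i), and noting that $39/20<2-1/40$, we get
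\[
 W(X)-NW_h\ge(A'(\ell)+\alpha)\sum_{\cA}s_e+ch^{39/20}\sum_{\cA}s_e^2+ch^5\Nh-Ch^{31/10}\Ni .
\]
Define
\[
 p_h=-\frac{2\sqrt2}{\ell^2}\bigl(A'(\ell)+\alpha\bigr)\asymp h^{5/2},
\]
and add $p_h$ times the inequality of Proposition~\ref{prop:volume}. The linear terms cancel. Since $p_h\eps\asymp h^{61/20}\gg h^{31/10}$, the left side of \eqref{eq:limit} is at least
\[
 c\Bigl(h^{39/20}\sum_{\cA}s_e^2+h^5\Nh+h^{61/20}\Ni\Bigr).
\]
For a deep cubic point, $d(x)\le C\bar s_x$ by (R1). There are at most $\Nh+C\Ni$ other points, and $d\le1$. This proves \eqref{eq:limit}.

\emph{Step 4: close pairs.} For a general $X$, as long as two points are closer than $2-\tau$, delete one of them together with its translates. Each deletion lowers $W$ by at least $c\tau^4=ch^{12/5}$. It raises the other terms on the left of \eqref{eq:limit} by $W_h+p_hv_h=O(h^{5/2})$. So it lowers the left side by at least $ch^{12/5}$. The final set $X_0$ is separated, so each deleted point affects $d$ at a bounded number of points of $X_0$. Thus \eqref{eq:limit} for $X_0$ implies \eqref{eq:limit} for $X$.

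Finally, if $V=Nv_h$ and $W(X)\le NW_h$, then $d\equiv0$. Every point then has the exact cubic pattern, and $X$ is congruent to $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\phi_1$ correspond to $h=h_0/2$. We have $V=Nv_h$ and $h\asymp\phi-\pK$.

\emph{Step 1: a competitor for the heavy ions.} If $N=4k^3$, then $F$ fits on the torus, and we take $\tilde X=F$. Otherwise we may assume that $N$ is large, since $d\le1$. Let $\tilde N$ be the least integer of the form $4k^3$ above $N$. The FCC lattice with $\tilde N$ points on the torus has spacing $2-\tilde h$, where $h\le\tilde h\le h+CN^{-1/3}\le h_0$. Applying \eqref{eq:limit} with parameter $\tilde h$ to $F$ gives
\begin{equation}\label{eq:lip}
 W_{\tilde h}\le W_h+C(\tilde h-h).
\end{equation}
Deleting $\tilde N-N$ points yields a set $\tilde X$ with $W(\tilde X)\le NW_h+CN^{2/3}$.

\emph{Step 2: a trial measure.} Distribute the light ions as in Proposition~\ref{prop:reduction}(ii) for $\tilde X$. Assign the heavy ions to the points of $\tilde X$ by a uniformly random permutation. Displace them independently and uniformly in balls of radius $\delta=Z^{-1/3}/4$.

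Away from the origin $\Delta G=1/V$, so averaging $G$ over such a ball adds $\delta^2/(10V)$. The displacements therefore raise the mean energy by at most $CN\delta^2$. The relative entropy of the trial measure with respect to the uniform one is
\[
 \log\frac{V^N}{N!\,(q\delta^3)^N}+N'\log\frac1{1-\phi}\le CNZ .
\]
The Gibbs variational principle and the nonnegativity of relative entropy give
\[
 \langle\EE\rangle_T\le e_0N+W(\tilde X)+CN(Z^{-2/3}+ZT).
\]
For $T=0$ this holds because a minimum does not exceed a mean.

\emph{Step 3: the lower bound.} By Proposition~\ref{prop:reduction}(i) and Theorem~\ref{thm:limit}, every configuration satisfies
\[
 \EE\ge e_0N+NW_h+ch^5\sum_xd(x)^2-CNZ^{-2/3}.
\]
Averaging and comparing with Step 2 proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:phase}]
By Proposition~\ref{prop:reduction}, $\min\EE/N=e_0+\min W/N+o(1)$. The competitor $\tilde X$ above gives $\limsup\min W/N\le W_*(\phi)$ for $\phi\le\phi_1$. Here we use \eqref{eq:lip}, the bound $W_h\le Ch^{7/2}$, and the fact that $W=0$ when the balls are disjoint. The matching lower bound is $W\ge0$ for $\phi\le\pK$ and \eqref{eq:limit} for $\phi>\pK$.

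For $N'=0$ we have $V=qN$, and \eqref{eq:limit} gives $e_{\mathrm J}\ge e_0+W_h+p_h(v_h-q)>e_0+W_h$ for all $h\le h_0$. This completes the proof of (i). If $\phi>\pK$, choose $h$ with $v_h>q/\phi$. Then \eqref{eq:limit} gives $\liminf\min W/N\ge W_h>0$, which proves (ii).

For (iii), let $X$ be a fixed lattice dilated to volume $q/\phi$ per point, and let $-\Delta\psi=n_X-\phi$. For $w\ge0$ we have $J_X(w)\le\frac12\int|\nabla\psi|^2$. For $w=\psi-\min\psi$, the two sides differ by $O(1-\phi)$ per point. Hence $W(X)/N$ is continuous as $\phi\to1$. By Lemma~\ref{lem:identity}, its limit is the one-component Coulomb energy per point minus $e_0$. This energy is strictly smaller for BCC than for FCC by \cite[Theorem~1]{MN}.
\end{proof}

\section{Further directions}\label{sec:future}

\paragraph{The full range of compositions.}
The FCC phase of the limit model begins at $\pK$ and ends before $1$. It is natural to guess that a single transition leads from FCC to BCC, with Wigner's conjecture at the endpoint. An explicit value of $\phi_1$ would already require an effective form of (K2).

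\paragraph{Long-range order at fixed contrast.}
At fixed $Z$ the light ions perturb the energy by $O(Z^{-2/3})$ per heavy ion. We do not know whether this can produce a very dilute array of dislocations or grain boundaries. Excluding it seems to require information on how the light ions order in the interstices.

\paragraph{Dilute heavy ions.}
For $\phi<\pK$, every packing of unit balls minimizes $W$. The arrangement of the heavy ions is then decided at a lower order in $Z$, presumably by the surface energy of the light ions along the balls and in the thin films between them.

\end{document}
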